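\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Extensive chaos in a stochastic model for wave turbulence}
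\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Wick ordered quintic NLS equation on a circle of large period $L$, truncated in frequency, damped, and driven by a thermal random force. The nonlinearity has size $\la=L^{-\gamma}$, $1/2<\gamma<1$. The viscosity lies between an arbitrary negative power of $L$ and a multiple of the kinetic rate $\la^2$. We prove that below an explicit threshold for the viscosity a positive fraction of the Lyapunov exponents are positive and of order $\la^2$. If the viscosity is $o(\la^2)$, the sum of the positive exponents is asymptotic to the total collision frequency of the wave kinetic equation.
\end{abstract}

\maketitle

\section{Introduction and results}

We study a weakly nonlinear Schr\"odinger equation (NLS) with small damping and a small random force. This is the Zakharov--L'vov model \cite{ZL} for wave turbulence (WT), whose formal expansions were analysed by Dymov and Kuksin \cite{DK1,DK2}. The statistical description used in WT rests on the belief that weakly interacting waves move chaotically, and that their collisions are the source of the chaos. We prove this for the exact solutions of a six-wave version of the model in thermal equilibrium, on the infinite time interval, and we compute the strength of the chaos.

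The results are stated below and their proof is outlined in Section~\ref{s2}. Sections~\ref{s3}--\ref{s5} deal with times of order $\la^{-2}\log L$, and Section~\ref{s6} with infinite time. Two lemmas are proved in Section~\ref{s7}.

\subsection{The setting}
Let $\Z_L=L^{-1}\Z$. Fix a function $\chi\in C^\infty(\R)$ which is positive on $(-1,1)$ and vanishes elsewhere. The unknowns are the Fourier coefficients $v_k$, $k\in\Z_L$, $|k|<1$, of a function $u=L^{-1/2}\sum v_ke^{2\pi ikx}$. Their number is $n=2L+O(1)$. They satisfy
\be\label{eq}
\dot v_k-ik^2v_k+\nu v_k=\frac{i\la}{L^2}\sum\nolimits'\chi(k)\prod_{i=1}^5\chi(k_i)\;v_{k_1}v_{k_2}v_{k_3}\bar v_{k_4}\bar v_{k_5}+\sqrt\nu\,\dot\beta_k .
\ee
The sum is taken over
$$
k_1+k_2+k_3=k_4+k_5+k,\qquad \{k_1,k_2,k_3\}\cap\{k_4,k_5,k\}=\emptyset,
$$
and $\beta_k$ are independent complex Wiener processes with $\EE|\beta_k(t)|^2=2t$. The second restriction is the Wick ordering. Thus \eqref{eq} is a truncated quintic counterpart of the cubic equation (2.1) in \cite{DK2}. We assume that
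$$
\la=L^{-\gamma},\qquad \tfrac12<\gamma<1 .
$$

For $\nu=0$ the system is Hamiltonian and preserves $\sum|v_k|^2$. So for every $\nu\ge0$ it preserves the Gaussian measure under which the $v_k$ are independent and $\EE|v_k|^2=1$. We always take $v(0)$ with this law.

The derivative of $v(t)$ with respect to $v(0)$ is $e^{-\nu t}U(t)$, where $U(t)$ is symplectic. Denote the singular values of $U(t)$ by $e^{\pm r_i(t)}$, $r_1\ge\dots\ge r_n\ge0$. For $\nu>0$ the diffusion \eqref{eq} is elliptic, hence ergodic. By the multiplicative ergodic theorem \cite{Ar}, $r_i(t)/t$ converges a.s.\ and in mean to a constant $\kappa_i$. The \emph{Lyapunov exponents} of \eqref{eq} are the $2n$ numbers $\pm\kappa_i-\nu$.

\subsection{The result}
Put $k_5=k_1+k_2+k_3-k_4-k$ and $\Om=k_1^2+k_2^2+k_3^2-k_4^2-k_5^2-k^2$, and define
\be\label{mu}
\Gamma(k)=24\pi\chi(k)^2\int_{\R^4}\delta(\Om)\prod_{i=1}^5\chi(k_i)^2\,dk_1\dots dk_4,\qquad \mu=\int\Gamma(k)\,dk .
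\ee
In Section~\ref{s5} we check that $0<\mu<\infty$. In the six-wave kinetic equation formally associated with \eqref{eq}, $\la^2\Gamma(k)$ is the equilibrium collision frequency of the mode $k$. So $\mu\la^2L$ is the total collision frequency of the system.

\begin{theorem}\label{main}
Fix any $\Lambda\ge1$. Then, uniformly in $L^{-\Lambda}\le\nu\le\Lambda\la^2$,
\be\label{sum}
\frac{\kappa_1+\dots+\kappa_n}{\la^2L}\to\mu\qquad\text{as }L\to\infty .
\ee
Moreover, $\kappa_1\le C_*\la^2$ for all large $L$, where $C_*$ depends only on $\gamma$ and $\chi$.
\end{theorem}

Since $n=2L+O(1)$, the next statement follows at once.

\begin{corollary}\label{cor}
Let $\nu$ be as in Theorem~\ref{main} and let $L$ be large.
\begin{enumerate}
\item If $\nu\le\rho\la^2$ with $\rho<\mu/2$, then at least $cL$ Lyapunov exponents exceed $c\la^2$, where $c=c(\rho,\gamma,\chi)>0$.
\item If $\nu=o(\la^2)$, then the sum of the positive exponents is $(\mu+o(1))\la^2L$.
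\item If $\nu>C_*\la^2$, then all exponents are negative.
\end{enumerate}
\end{corollary}

So the passage from stability to chaos takes place exactly in the kinetic regime $\nu\sim\la^2$. In terms of the parameter $\la^2/\nu$ of \cite{DK2}, the system is stable for small values and chaotic for large ones. The sum in (2) is the quantity which Pesin's formula identifies with the entropy \cite{LY}. It is proportional to the volume, and to leading order it does not depend on the noise.

Our second result concerns finite times and includes the Hamiltonian case $\nu=0$. We denote
$$
\cD(U)=\sum_{i=1}^n\log\cosh r_i .
$$

\begin{theorem}\label{finite}
There are $c,\delta'>0$, depending only on $\gamma$ and $\chi$, with the following property. Put $\bar t=\delta'\la^{-2}\log L$. If $0\le\nu\le\Lambda\la^2$ and $L$ is large, then
\begin{enumerate}
\item[(a)] $\PP\big(\sup_{t\le\bar t}\|U(t)\|>L\big)\le e^{-L^c}$;
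\item[(b)] $|\EE\cD(U(t))-\mu\la^2Lt|\le L^{1-c}$ for $t\le\bar t$;
\item[(c)] $L^{-1}\EE\sum_i\cosh^{-2}r_i(t)\to0$ when $L\to\infty$, $\la^2t\to\infty$ and $t\le\bar t$.
\end{enumerate}
\end{theorem}

\subsection{Earlier work}
The papers \cite{DK1,DK2} derive the wave kinetic equation for truncated expansions of the damped/driven cubic NLS. Exact solutions were treated by Grande and Hani \cite{GH} below the kinetic time $\la^{-2}$. For the Hamiltonian cubic NLS in dimension $d\ge3$, Deng and Hani \cite{DH1,DH2} reached the kinetic time and then the whole lifespan of the kinetic solution. The equilibrium problem goes back to Lukkarinen and Spohn \cite{LS}. In dimension one, the results of \cite{Va,VW} for four-wave systems stop at the powers $5/8$ and $2/3$ of the kinetic time. The quintic equation on a large circle is studied in \cite{Ba,dS}. These works describe spectra and correlations, and do not address Lyapunov exponents.

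The distribution of exponents in the large volume limit was discussed by Ruelle \cite{Ru} and studied numerically for oscillator chains in \cite{LPR}. For dilute gases the entropy was computed by nonrigorous kinetic theory in \cite{vB}. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP,BP} proved that the top exponent is positive for the Lorenz~96 and Galerkin--Navier--Stokes systems with small viscosity and noise. There the dimension is fixed before the viscosity is sent to zero. Blumenthal, Xue and Young \cite{BXY} estimated the exponent of the standard map with very small noise, using the strong expansion caused by a large parameter. We know of no earlier theorem which gives, for weakly nonlinear waves, an extensive number of positive exponents or the asymptotics of their sum.

The proof uses several known ideas. Operator norms of reshaped tensors are used as in \cite{DNY}. They are estimated by iterating the noncommutative Khintchine inequality, as in \cite{BLNH}; see \cite{BDH} for the use of this inequality in a linear kinetic problem. Section~\ref{s6} adapts the avalanche principle of Goldstein and Schlag \cite{GS} and the subharmonicity argument of Herman \cite{He,AB}.

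\subsection{Discussion of results}
The hypotheses are restrictive in three ways. First, the force is thermal, so the stationary state carries no cascade. Second, the nonlinearity is truncated and has no four-wave part. We use the six legs of the vertex in an essential way, and the proof does not cover the cubic equation. Third, the kinetic time satisfies $L\ll\la^{-2}\ll L^2$. The upper bound keeps the exact resonances from dominating. The lower bound is a limitation of the method, and it excludes the very large periods considered in \cite{DK1}. We prove nothing about the infinite-time exponents when $\nu=0$.

\medskip\noindent\textbf{Notation.}
The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. The period $L$ is always large. A quantity is \emph{negligible} if it is $O(L^{-q})$ with $q$ as large as we wish. An event is \emph{overwhelming} if its complement has negligible probability.

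\section{Preliminaries and outline of the proof}\label{s2}

\subsection{Interaction representation}
Put $a_{k,+}=e^{-itk^2}v_k$ and $a_{k,-}=\bar a_{k,+}$. In these variables \eqref{eq} reads
$$
\dot a=\cT(t)[a^5]-\nu a+\sqrt\nu\,\dot\beta,\qquad a\in\C^{2n},
$$
with new Wiener processes. The tensor $\cT(t)$ has six indices, which we call \emph{legs}. It is symmetric in the five legs into which $a$ is inserted. A leg with index $(k_i,\sigma)$ has \emph{momentum} $k_i$ and \emph{charge} $e_i$. The charge is $\sigma$ for these five legs and $-\sigma$ for the sixth. Two legs are \emph{paired} if they have equal momenta and opposite charges.

An entry of $\cT$ vanishes unless $\sum e_i=\sum e_ik_i=0$ and no two legs are paired. Otherwise, up to a bounded factor which depends only on the charges, it equals
$$
\la L^{-2}e^{it\Om}\prod\chi(k_i),\qquad \Om=\sum e_ik_i^2 .
$$
The law of the process is invariant under $a_{k,\sigma}\mapsto e^{i\sigma(\theta_0+\theta_1k)}a_{k,\sigma}$. Hence the expectations of all tensors below conserve charge and momentum.

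The derivatives of the vector field are the tensors
$$
V_j(t)=\frac{5!}{(6-j)!}\,\cT(t)[a(t)^{6-j}],\qquad 1\le j\le6 ,
$$
where $V_j$ has $j$ legs. Since $\cT$ has no paired legs, they are Wick polynomials of the Gaussian vector $a(t)$. From now on $U$ is the solution of $\dot U=V_2U$, $U(0)=1$. This changes $U$ by a unitary factor only. The law of the singular values of $U(t+s)U(s)^{-1}$ does not depend on $s$.

\subsection{Symplectic matrices}
A symplectic matrix has the form $g=\left(\begin{smallmatrix}A&B\\ \bar B&\bar A\end{smallmatrix}\right)$ with $g^*=\Sigma g^{-1}\Sigma$. Here $\Sigma=\Pi_+-\Pi_-$, and $\Pi_\pm$ are the projections to the two blocks. The singular values of $A$ are $\cosh r_i$, so $\cD(g)=\log|\det A|$. The matrices $W(g)=A^{-1}B$ and $Z(g)=\bar BA^{-1}$ are symmetric, and
$$
1-WW^*=(A^*A)^{-1},\qquad 1-Z^*Z=(AA^*)^{-1}.
$$
Block multiplication gives
\begin{gather}
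A(g_2g_1)=A_2(1+W_2Z_1)A_1,\label{AA}\\
Z(g_2g_1)-Z_2=(A_2^T)^{-1}Z_1(1+W_2Z_1)^{-1}A_2^{-1}.\label{ZZ}
\end{gather}
In particular,
\be\label{subadd}
\cD(g_2g_1)\le\cD(g_2)+\cD(g_1)+n\log2 .
\ee
Also $\cD(g^{-1})=\cD(g)$ and $\cD(U(t))\le n\int_0^t\|V_2\|$. The last bound has polynomial moments, and it lets us discard events of negligible probability in expectations of $\cD$.

\subsection{Outline of the proof}
We do not expand the solution in $\la$. Instead we run a continuity argument for the bound $\|U\|\le L^\delta$ with small $\delta$.

\emph{Step 1.} While this bound holds, $a$ is a Lipschitz function of the Gaussian input. Concentration of measure then controls the time integrals of the $V_j$ (Section~\ref{s3}).

\emph{Step 2.} The next increment of $U$ is almost uncorrelated with functions of the present value of $U$. Four integrations by parts express the correlation through finitely many diagrams, and each of them is small (Section~\ref{s4}).

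\emph{Step 3.} Hence expectations of functions of $U$ evolve as if the increments were independent. For $\tr(UU^*)^p$ this closes the continuity argument. Two other functions give (b) and (c) of Theorem~\ref{finite} (Section~\ref{s5}).

\emph{Step 4.} By (b) and (c), the function $\cD$ is almost additive over any fixed number of intervals of length $\bar t/2$. The noise makes the loss at any junction at most $CL\log L$, whatever the past. Together these facts give Theorem~\ref{main} (Section~\ref{s6}).

\section{Tensors and a priori estimates}\label{s3}

\subsection{Parameters and norms}
We set
$$
c_0=\min(\gamma-\tfrac12,1-\gamma),\qquad \eps=L^{-c_0/5},\qquad\tau=L^\theta,\qquad K=L^\delta,
$$
where $\theta$ is small in terms of $c_0$, and $\delta$ is small in terms of $\theta$. The exponents $C$ in $K^C$ and $\tau^C$ are absolute. So we may assume that $K^C\le\tau^{1/4}$ and $\tau^C\eps\le\tau^{-1}$. Constants and powers of $\log L$ are absorbed in $K$.

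The \emph{grid} consists of the times $t_j=j\tau$. Let $\ell$ be a multiple of $\tau$ with $\ell\sim K^{-C_0}\la^{-2}$. The absolute constant $C_0$ is chosen in Lemma~\ref{improve}. We work on an interval $[0,t_*]$ with $t_*\le\bar t$, and call its subintervals of length at most $\ell$ \emph{windows}. It is covered by $K^C$ windows.

A \emph{splitting} of a tensor divides its legs into inputs and outputs, and so makes it an operator. Let $|Q|_*$ be the largest norm of a splitting with both sides nonempty. Let $|Q|_b$ be the largest norm of a \emph{balanced} splitting, one with at least two legs on each side. Let $|Q|_{\rm inj}$ be the norm of $Q$ as a multilinear form. We constantly use the following rule. If tensors are joined along some legs and the joints are oriented without cycles, then the norm of the resulting operator is at most the product of the norms of the induced splittings.

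For a function of time with values in a normed space put
$$
[V]=\sup_{J,\om}\Big\|\int_Je^{i\om t}V\,dt\Big\|,\qquad \|f\|_\cW=\sup_J\sum_{m\ge0}\|f_m^J\| .
$$
Here $J$ is a window, $\om\in\R$, and $f_m^J$ are the coefficients of the cosine series of $f$ on $J$. A subscript on $[V]$ names the tensor norm. The norm $\|\cdot\|_\cW$ is submultiplicative, and $[Vf]\le[V]\,\|f\|_\cW$. If $\dot f=V$ and $\|V\|_2\le L^C$, then on a window with left end $t^0$
\be\label{duh}
\|f-f(t^0)\|_\cW\le C\log L\,[V]+L^{-10}.
\ee
Indeed, $\|f_m\|\le C[V]/m$ by integration by parts, and the terms with $m\ge L^{C'}$ are estimated by Bessel's inequality.

\subsection{The vertex}
For a window $J$ define
$$
\hat\cT=\int_Je^{i\om t}\cT\,dt,\qquad \hat\cT^\circ=\sum_{t_j\in J}e^{i\om t_j}\int_{t_j}^{t_{j+1}}\cT\,dt .
$$

\begin{lemma}\label{vertex}
The splittings of $\hat\cT$ of types $1|5$, $2|4$ and $3|3$ have norms at most
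$$
K^C(\la^2\ell)^{1/2},\qquad K^C\la\sqrt L,\qquad K^C\la ,
$$
respectively, where $C$ does not depend on $C_0$. For $\hat\cT^\circ$ the same holds with an additional factor $\tau$. The factor $\prod\chi$ may be replaced by any bounded function.
\end{lemma}

\begin{proof}
Take $j\ge2$ legs, no two of them paired, and prescribe their charges and $\sum e_ik_i$. Let $N_j$ be the largest number of choices of momenta with $\sum e_ik_i^2$ in an interval of length $1/\ell$. Then
\be\label{count}
N_2\le KL^2/\ell,\qquad N_j\le KL^{j-1}/\ell\quad(j\ge3).
\ee
Indeed, $L^2\sum e_ik_i^2$ is an integer, and for $j=2$ it takes each value at most twice. For $j=3$ put $Q=L\sum e_ik_i$, $x=L(k_1-k_3)$ and $y=L(k_2-k_3)$. For the charges $(+,+,-)$ and $(+,+,+)$ this integer equals
\be\label{forms}
Q^2-2xy\qquad\text{and}\qquad\tfrac13Q^2+\tfrac23(x^2-xy+y^2),
\ee
and $xy\ne0$ in the first case. So the divisor bound applies. For $j>3$ we fix $j-3$ of the legs.

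Next divide the bounded range of $\Om$ into intervals of length $1/\ell$. The suprema over these intervals satisfy
\be\label{kernel}
\sum\sup\Big|\int_Je^{it(\Om+\om)}dt\Big|+\sum\sup\Big|\sum_{t_j\in J}e^{it_j(\Om+\om)}\Big|\le C\ell\log L .
\ee
By the Schur test, a splitting of $\hat\cT$ of type $j|6-j$ has norm at most $K\la\ell L^{-2}(N_jN_{6-j})^{1/2}$, where $N_1=1$. For $\hat\cT^\circ$ the integral over one step gives the factor $\tau$.
\end{proof}

\subsection{Good inputs}
The Gaussian input is $\xi=(a(0),\beta)$. Let $\cH$ be its Cameron--Martin space, and let $\p$ be the derivative along $\cH$. It adds one leg to a tensor. For $1\le\varrho\le2$ let $\cG_\varrho(t_*)$ be the set of inputs for which, on $[0,t_*]$,
\begin{gather*}
\|U\|\le\varrho K,\qquad\|a\|\le\varrho L,\qquad[V_j]_*\le\varrho K^{-6}\quad(2\le j\le6),\\
[V_3]_{\rm inj}\le\varrho\eps,\qquad[V_j]_b\le\varrho\eps^{j-2}\quad(4\le j\le6).
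\end{gather*}
On $\cG_2$ inequality \eqref{duh} gives, on each window,
\be\label{UW}
\|U^{\pm1}\|_\cW\le CK,\qquad\|U\,U(t^0)^{-1}-1\|_\cW\le CK^{-6}\log L .
\ee
For $h=(h_0,h(\cdot))\in\cH$ we have $\p a(t)h=U(t)b(t)h$, where
$$
b(t)h=e^{-\nu t}h_0+\sqrt\nu\int_0^te^{-\nu(t-s)}U(s)^{-1}\dot h(s)\,ds .
$$
Since $\nu\ell\le1$, the cosine coefficients of $b$ satisfy $\sum(1+m^2)\|b_mh\|^2\le CK^2\|h\|^2$. Hence
\be\label{da}
\|\p a\,h\|_\cW\le K^3\|h\|,\qquad \p a=f+\text{negligible},\quad\|f\|_\cW\le K^3 ,
\ee
where $f$ is operator valued and is obtained by truncating the series of $b$. Finally,
\be\label{dU}
\p V_j=V_{j+1}[\p a],\qquad\p U(t)=U(t)\int_0^tU^{-1}V_3[\p a]\,U\,ds .
\ee

\begin{lemma}\label{ampl}
If $\PP(\cG_{3/2}(t_*))\ge\frac12$, then
\be\tag{H}
\PP(\cG_2(t_*))\ge1-e^{-K^2/2}.
\ee
\end{lemma}

\begin{proof}
Let $\xi\in\cG_{3/2}$ and $\|h\|\le K$, and move along the segment from $\xi$ to $\xi+h$. While we stay in $\cG_2$, \eqref{da} and \eqref{dU} give
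$$
\|\p_ha\|\le K^4,\qquad[\p_hV_2]_*\le K^4[V_3]_{\rm inj},\qquad\|\p_hU\|\le K^C\eps .
$$
For $j\ge3$ we add the inserted leg to the smaller side of a splitting and get $[\p_hV_j]_*\le K^4[V_{j+1}]_b$. Each of these bounds is much smaller than the corresponding threshold in the definition of $\cG_\varrho$. So $\xi+h\in\cG_2$. By Borell's inequality \cite{Bo}, the $K$-neighbourhood along $\cH$ of a set of probability at least $\frac12$ has probability at least $1-e^{-K^2/2}$.
\end{proof}

\subsection{Concentration}
From here to Section~\ref{s53} we assume (H). We write $X\prec Y$ if the event $X\le K^CY$ is overwhelming. Two conventions are in force.

First, inside expectations a function of the path up to time $t$ is multiplied by
$$
\psi_t=\phi\Big(L^{-11}\int_0^t\big(\|U\|_2^4+\|a\|^8\big)ds\Big).
$$
Here $\phi$ is smooth, compactly supported and equal to $1$ on $[0,1]$. On the support of $\psi_t$ the matrix $U$ is polynomially bounded on $[0,t]$. So all derivatives of fixed order of our functions have polynomial moments. As $\psi_t=1$ on $\cG_2$, the terms in which $\psi_t$ is differentiated are negligible, and so is the effect of changing $t$. We do not display $\psi_t$.

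Second, all our functions of time are H\"older continuous, with norms that have polynomial moments. So a supremum over times, windows or frequencies reduces to a maximum over polynomially many values, and $\prec$ passes to such suprema.

We use two classical inequalities. Let $g=(g_i)$ be standard Gaussian variables independent of $\xi$, indexed by a basis of $\cH$, and let $q\ge2$. For a function $F(\xi)$ with values in a normed space, Pisier's inequality \cite{Pi} says that
$$
\EE\|F-\EE F\|^q\le(\pi/2)^q\,\EE\|\p F[g]\|^q .
$$
For matrices $Q_i$ of size at most $d$, the noncommutative Khintchine inequality \cite{LP} gives
$$
\Big(\EE\big\|\sum g_iQ_i\big\|^q\Big)^{1/q}\le C_qd^{1/q}\max\Big(\big\|\sum Q_iQ_i^*\big\|,\big\|\sum Q_i^*Q_i\big\|\Big)^{1/2}.
$$
Taking $q$ large we obtain the following principle.

\smallskip
(P) \emph{A splitting of $F-\EE F$ has norm $\prec Y$ if this holds for the two splittings of $\p F$ in which the new leg is an input or an output. Also, $\|\p F\|_2\prec Y$ implies $\|F-\EE F\|_2\prec Y$.}

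\begin{lemma}\label{wick}
Let $Q(t)$ be a deterministic tensor, and let ${:}Q[a^m]{:}$ be the Wick polynomial obtained by inserting $a(t)$ in $m$ of its legs. Let $I_\om$ be either $\int_Je^{i\om t}\,\cdot\,dt$ or $\sum_{t_j\in J}e^{i\om t_j}\,\cdot$. Fix a splitting of the remaining legs. If all its extensions to $I_\om Q$ have norm at most $Y$ for all $\om$, then $\sup_\om\|I_\om\,{:}Q[a^m]{:}\|\prec Y$. The same holds for Hilbert--Schmidt norms. The exponent in $\prec$ does not depend on $C_0$.
\end{lemma}

\begin{proof}
For $m\ge1$ the polynomial has zero mean, since $a(t)$ is Gaussian. Its derivative is a sum of Wick polynomials of degree $m-1$ with $\p a$ inserted in one leg. Expand $\p a$ by \eqref{da}; this only shifts $\om$. Now apply (P) and induction on $m$.
\end{proof}

\begin{lemma}\label{improve}
If $C_0$ is large enough, then the bounds on the $V_j$ in the definition of $\cG_1(t_*)$ hold with overwhelming probability.
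\end{lemma}

\begin{proof}
Lemmas~\ref{vertex} and \ref{wick} give $[V_j]_*\prec K^{-C_0/2}+L^{-c_0}$ and $[V_j]_b\prec L^{-c_0}$. We fix $C_0$ accordingly. It remains to show that $[V_3]_{\rm inj}\prec L^{-c_0/2}$.

By Pisier's inequality it suffices to bound $|Q[g]|_{\rm inj}$ for a fixed tensor $Q$ with four legs, $|Q|_*\prec1$ and $|Q|_b\prec L^{-c_0}$. Let $Q_z$ be the matrix obtained from $Q[g]$ by fixing the index $z$ of one leg, and put $S=\sum_zQ_z\otimes\bar Q_z$. Then $|Q[g]|_{\rm inj}^2$ is at most the supremum of $|\langle h\otimes\bar h,S\,h'\otimes\bar h'\rangle|$ over unit vectors. The contribution of $\EE S$ is at most $|Q|_b^2$.

To $S-\EE S$ we apply (P) twice. We get two copies of $Q$ joined along $z$. Each copy has an input, an output and one more free leg. Orient the joint so that the first copy is balanced. This gives $\|S-\EE S\|\prec|Q|_b|Q|_*$.
\end{proof}

\section{Diagrams and the main estimate}\label{s4}

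Put $P=UU^*$ and
$$
M_j=5\int_{t_j}^{t_{j+1}}\cT(t)[a(t_j)^4]\,dt .
$$
The matrix $M_j$ is the leading part of the relative increment of $U$ over one step.

\begin{proposition}\label{memory}
Assume {\rm(H)}, and let $J$ be a window with left end $t^0$. Let $\Phi=P^p$ and $\Theta=\EE\tr P(t^0)^p$, where $p\ge5$ is a fixed integer. Or let $\Phi$ be a product of at most twenty factors among $U^{\pm1}$, $\Pi_\pm$, $A^{-1}$, $(A^*)^{-1}$, and $\Theta=n$. Then
$$
\Big|\EE\sum_{t_j\in J}\tr\big(M_j\Phi(t_j)\big)\Big|\le K^C\tau^{-1/2}\,\Theta .
$$
\end{proposition}

It is important that $C$ does not depend on $p$. The rest of the section is the proof.

\subsection{Construction of the diagrams}
The Hamiltonian part of the generator is skew-symmetric with respect to the invariant measure, and the remaining part is symmetric. So, given $x=a(t_j)$, the past solves the equation with reversed Hamiltonian vector field, driven by a noise independent of $x$. Let $\nabla$ be the derivative in $x$ with this noise fixed. Then
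\begin{gather*}
\nabla a(s)=E(s,t_j),\qquad E(s,t):=e^{-\nu(t-s)}U(s)U(t)^{-1},\\
\nabla E(s,t)=-\int_s^tE(s,s')\,V_3(s')[\nabla a(s')]\,E(s',t)\,ds',
\end{gather*}
and \eqref{dU} holds with $\nabla$ in place of $\p$. As $M_j$ is a Wick polynomial in $x$, Gaussian integration by parts turns $\EE\tr(M_j\Phi)$ into the contraction of $5\int_{t_j}^{t_{j+1}}\cT$ with $\EE\nabla^4\Phi$.

By these formulas, $\nabla^4\Phi$ is a finite sum of integrals indexed by trees with six leaves. Two leaves are the matrix indices of $\Phi$. We call the path between them the \emph{line}. An inner vertex has degree $i\ge3$ and carries $V_i$ at its own time. These times are integrated over $[0,t_j]$, subject to some order constraints.

An edge carries a product of matrices $U^{\pm1}$ at the times of its ends or at $t_j$, of damping factors and of constant matrices. The edges of the line also carry factors of $\Phi(t_j)$. An edge off the line which ends in a leaf carries $E(s,t_j)$. We get a \emph{diagram} by attaching the six leaves to the vertex $\cT$.

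Call a matrix function $F$ of time \emph{regular} if $\|F\|_\cW$ and $\|\p F\|_\cW$ are at most $K^C$ on $\cG_2$, where $\p F$ is measured in $|\cdot|_*$. Call an edge regular if, once its times are placed in windows, it carries a product of regular functions. By \eqref{duh}--\eqref{dU}, $U^{\pm1}$ are regular. So are the damping factors, since $\nu\ell\le1$. So are $A^{-1}$ and $(A^*)^{-1}$, by \eqref{UW} and the Neumann series. Finally, $e^{-C|y|}P^{iy}$ is regular for real $y$. To see this, use the Cauchy integral over a contour at distance $cK^{-2}$ from the spectrum of $P(t^0)$, and the bound $\|P-P(t^0)\|_\cW\ll K^{-2}$.

\subsection{Reduction to one large edge}
Let $\Phi=P^p$. Then at most five distinct edges of the line carry powers $P^{z_i}$, with $z_i\ge0$ and $\sum z_i=p'\le p$. The expectation of the diagram is an analytic function of complex $z_i$ with sum $p'$. It is bounded when all $\Real z_i\ge0$. Multiply it by $\exp\sum z_i^2$ and apply the three lines theorem. We see that it suffices to treat the case when one edge carries $P^{p'+iy}$ and the others carry imaginary powers. A loss $e^{C|y|}$ is allowed for each imaginary part.

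So all edges are regular, except that one edge of the line carries the additional factor $\Xi=P^{p'}$. By \eqref{UW}, the norm $\|\Xi\|_\cW$, computed with $\|\cdot\|_1$, is at most $C_p\tr P(t^0)^p$. In the second case of the proposition we put $\Xi=1$ on any edge of the line.

Place the time of each inner vertex in a window, and expand all factors on the edges in cosine series. Replace each order constraint by a trigonometric polynomial with negligible $L^1$ error, the sum of whose coefficients is $O(\log L)$ in modulus. The diagram becomes a superposition, with total weight $K^C$, of time-independent networks. In these networks $\cT$ is replaced by $\hat\cT^\circ$, the inner vertices have $|\cdot|_*\le1$, and the edges have norm at most one.

Cut the edge which carries $\Xi$. This gives an operator $\mathcal X$, and $|\tr(\Xi\mathcal X)|\le\|\Xi\|_1\|\mathcal X\|$. It remains to prove that $\|\mathcal X\|\prec\tau^{-1/2}$.

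\subsection{Diagrams with a balanced cut}
Suppose that the cut edge joins two inner vertices. It separates the tree into two subtrees, with at least two leaves each. Orient the first subtree from the cut to $\hat\cT^\circ$, and the second from $\hat\cT^\circ$ to the cut. Then $\hat\cT^\circ$ is balanced, and $\|\mathcal X\|\le\tau K^C\la\sqrt L$.

Now suppose that the cut edge ends in a leaf, which we call the root. To evaluate $\mathcal X$ we insert a unit vector $h$ in a leg of $\hat\cT^\circ$ and a unit vector $h'$ at the root. Assume that some edge divides the other five leaves as $2|3$. The subtree on the side of the root, with $h'$ inserted, has Hilbert--Schmidt norm at most $1$. The other subtree has operator norm at most $1$ and acts on $\C^{2n}$, so its Hilbert--Schmidt norm is at most $C\sqrt L$. Thus the whole tree, as a matrix of type $2|3$, has trace norm at most $C\sqrt L$. The matrix $\hat\cT^\circ[h]$ of type $2|3$ has norm at most $\tau K^C\la$. Again $\|\mathcal X\|\le\tau K^C\la\sqrt L$.

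Both bounds suffice because $\gamma>1/2$.

\subsection{The two remaining diagrams}
In the remaining trees, every edge between inner vertices separates the root and one more leaf from the other four leaves. There is at most one such edge. So there are two possibilities.
\begin{itemize}
\item The tree has a single inner vertex $w$, which carries $V_6$.
\item It has two inner vertices. One is trivalent and adjacent to the root. The other, $w$, carries $V_5$ and is adjacent to four leaves.
\end{itemize}
In these cases we do not expand the uncut edges between $w$ and $\cT$, and we keep the constraint that the time of $w$ precedes $t_j$. Define
$$
\cR_4=\sum_{t_j\in J}e^{i\om t_j}\int_{t_j}^{t_{j+1}}\!dt\int_{s\in J',\,s<t_j}\!e^{i\om's}\;\cT(t)\,(F_1\otimes\dots\otimes F_4)\,V_6(s)\,ds .
$$
Here $J'$ is a window, and $F_i(s,t_j)$ are regular edges, at least three of which are $E(s,t_j)$. The free legs are $h,y$ at $\cT$ and $z,y'$ at $w$. Let $\cR_3$ be the same tensor with $V_5$ in place of $V_6$, so that $z$ is absent. Let $\cR_2$ be obtained from $\cR_4$ by joining $y$ and $y'$ with a fifth regular edge inside the integral. The next lemma covers both diagrams and completes the proof of Proposition~\ref{memory}.

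\begin{lemma}\label{rung}
The operators $\cR_2:z\to h$, $\cR_3:(y,y')\to h$ and $\cR_4:(y,y')\to(h,z)$ have norms $\prec\tau^{-1/2}$.
\end{lemma}

We need the following fact, proved in Section~\ref{s72}. It is the only place in the proof of the proposition where we use that $\cT$ is later than $w$.

\begin{lemma}\label{disp}
Replace $F_1,\dots,F_4$ in $\cR_4$ by their expectations, and fix the index of one free leg at each vertex. Then the sum of the moduli of the entries over the other two legs is at most $K^C\tau^{-1/2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{rung}]
We apply (P). In all three operators $w$ has a free input and $\cT$ has a free output. Let $\p$ fall on an edge, which then becomes a tensor with three legs, and expand all edges as before.

If the new leg is an input, we use the order: differentiated edge, $w$, $\cT$. Then $w$ has two inputs and at least three outputs. If the new leg is an output, we use the order: $w$, $\cT$, differentiated edge. Then $\cT$ has two outputs and at least three inputs. In both cases one vertex is balanced, and the norm is $\prec\tau\eps$. So $\cR_2$ and $\cR_4$ are within $K^C\tau\eps$ of their expectations.

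Next we replace the five edges in $\EE\cR_2$ by their expectations, one at a time. We use the Gaussian formula
$$
\operatorname{Cov}(F,G)=\int_0^1\EE\sum_i\p_iF(\xi)\,\p_iG(\xi_\rho)\,d\rho ,
$$
where $\xi_\rho$ is a copy of $\xi$ with correlation $\rho$. In each error term, two edges are replaced by $S=\sum_i\p_iF\otimes\p_iF'$. After expansion, $\|S\|_2\prec\sqrt L$. Insert unit vectors $h,h'$ in the two free legs, and regard both vertices as matrices between these two edges and the other three. The matrix $\hat\cT^\circ[h]$ has norm at most $\tau K^C\la$. The matrix at $w$ has Hilbert--Schmidt norm at most $1$. So the error is at most
\be\label{cov}
\tau K^C\la\sqrt L .
\ee
The expectation of the fifth edge is diagonal. Expanding it and using Lemma~\ref{disp}, we get the bound for $\cR_2$.

To $\EE\cR_4$ we apply the Schur test. This tensor conserves charge and momentum. Once one leg at each vertex is fixed and the remaining charges are chosen, the momenta of the other two legs determine each other. So a row or column sum of moduli is a sum of at most four entries of tensors $\EE\cR_2$. In each of them the fifth edge is a constant partial permutation matrix with unimodular entries. Hence \eqref{cov} and Lemma~\ref{disp} give the bound for $\cR_4$.

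Finally, $\EE\cR_3=0$, because $\cR_3$ is odd in $\xi$. It remains to treat the term of $\p\cR_3$ in which $\p$ falls on $V_5$. By \eqref{da}, it is a superposition of tensors $\cR_4$ with bounded operators on the leg $z$. If $z$ is an input, then $w$ is balanced. If $z$ is an output, we use the bound just proved.
\end{proof}

\section{Proof of Theorem~\ref{finite}}\label{s5}

\subsection{One step of the grid}
Call a tensor with $i$ legs \emph{local} if it conserves charge and momentum and its entries are $O(L^{1-i/2})$. For example, $\la^{-1}\cT$ is local. This class is preserved by joining two tensors along one leg, and by pairing two legs of one tensor and summing. A local tensor has $\|\cdot\|_2\le C\sqrt L$ and, by the Schur test, $|\cdot|_*\le C$. Insert the Gaussian vector $a(t)$ in some of its legs, leaving at least two legs free. By Wick's expansion and (P), the result has $\|\cdot\|_2\prec\sqrt L$ and $|\cdot|_*\prec1$.

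Let $g_j=U(t_{j+1})U(t_j)^{-1}$. Expand $g_j$ in the Dyson series to second order, and use It\^o's formula twice to freeze $a$ at the time $t_j$. The bounds above and the Burkholder inequality in Hilbert space give
\begin{gather}
g_j=1+M_j+M_j'+N_j+R_j,\label{step}\\
\|M_j\|\prec\la\tau,\qquad\|M_j'\|_2+\|N_j\|_2\prec\la^2\tau^2\sqrt L,\qquad\|R_j\|_2\prec\la^3\tau^3\sqrt L .\notag
\end{gather}
Here
$$
M_j'=\iint_{t_j<s<t<t_{j+1}}\big(V_2(t)V_2(s)+V_3(t)[V_1(s)]\big)\,ds\,dt ,
$$
with all $V_i$ evaluated at $a(t_j)$. The stochastic integral $N_j$ has zero mean given the past. The damping is included in $R_j$, as $\nu\le K\la^2$. Over a window the remainders add up to at most $\tau^2K^C\la\sqrt L$.

\subsection{Terms of second order}
Let $G(r,x)=\int\chi(k)^2e^{irk^2+2\pi ikx}dk$. Then $\|G(r,\cdot)\|_{L^\infty}\le C\langle r\rangle^{-1/2}$, and $\|G(r,\cdot)\|_{L^2}$ is constant. For any four charges, the function
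$$
S(r,q)=\int_{\sum e_ik_i=q}e^{ir\sum e_ik_i^2}\prod_{i=1}^4\chi(k_i)^2\,dk_1dk_2dk_3
$$
is the Fourier transform of a product of four factors $G$ or $\bar G$. Therefore
\be\label{osc}
\|S(r,\cdot)\|_{L^2}\le C\langle r\rangle^{-3/2}.
\ee
Let $F_\tau(\Om)=(2\pi\tau)^{-1}|\int_0^\tau e^{it\Om}dt|^2$ be the Fej\'er kernel. Define
$$
\sigma(k,k')=48\pi\chi(k)^2\chi(k')^2\int F_\tau(\Om)\prod_{i=1}^4\chi(k_i)^2\,dk_1dk_2dk_3 ,
$$
where $k_4=k_1+k_2+k_3-k-k'$ and $\Om=k_1^2+k_2^2+k_3^2-k_4^2-k^2-k'^2$. By \eqref{osc}, the integral \eqref{mu} converges and
\be\label{sig}
\iint\sigma=2\mu+O(\tau^{-1/2}).
\ee
Moreover, for each small $\eta>0$,
\be\label{pos}
\sigma(k,k')\ge c_\eta>0\qquad\text{if }|k|\le1-\eta,\ |k-k'|\le\eta/100 .
\ee
Indeed, fix $k_4$ within $\eta/100$ of $k$. By \eqref{forms}, $\Om$ is a positive definite binary form in the remaining variables, minus a small nonnegative constant. So on the set where all $|k_i-k|\le\eta/2$, its density is bounded below on an interval $[0,c\eta^2]$. In particular, $\mu>0$.

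Below, $m_j$ is the upper right block of $M_j$.

\begin{lemma}\label{aver}
{\rm(i)} Let $Q_j$ be $M_j'$, or a product of two factors $M_j$ or $M_j^*$, possibly with $\Pi_\pm$ between them. Then $Q_j=Q_j^0+Q_j^1+Q_j^2$, where $Q_j^0$ is diagonal,
$$
\|Q_j^0\|+\|Q_j^1\|_2\le C\la^2\tau
$$
with overwhelming probability, and
$$
\sup_\om\Big\|\sum_{t_j\in J}e^{i\om t_j}Q_j^2\Big\|\prec\tau^CL^{-c_0}.
$$

{\rm(ii)} Let $X,Y$ be random $n\times n$ matrix functions with $\|X\|_\cW,\|Y\|_\cW\prec1$. Then, up to errors $\prec n\tau^CL^{-c_0}$,
\begin{align*}
\sum_{t_j\in J}\tr(Xm_jYm_j)&=0,\\
\sum_{t_j\in J}\tr(Xm_jYm_j^*)&=\frac{\la^2\tau}L\sum_{t_j\in J}\sum_{k,k'}\sigma(k,k')X_{kk}Y_{k'k'},
\end{align*}
where $X,Y$ are taken at $t_j$.
\end{lemma}

\begin{proof}
Consider a local tensor with $i$ legs, multiplied by $\la^2\tau^2e^{i\Om t_j}$, and apply $\sum_je^{i\om t_j}$. Say that an index is \emph{fully paired} if its legs can be divided into pairs. Any other index has three legs, no two of which are paired. By \eqref{count} and \eqref{kernel}, the part of the sum which is not fully paired has Hilbert--Schmidt norm at most $\tau^2K^C(L/\ell)^{1/2}$. The fully paired part has at most $CL^{i/2}$ entries, so its Hilbert--Schmidt norm is at most $C\tau L^{1-i/4}$. By Lemma~\ref{wick}, all Wick polynomials built from such tensors are $\prec\tau^CL^{-c_0}$, except when $i=2$, or when $i=4$ and the index is fully paired.

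(i) Expand $Q_j$ in Wick polynomials of $a(t_j)$. All contractions go between the two vertices. The term $i=2$ is the diagonal matrix $Q_j^0=\EE Q_j$. In the exceptional term with $i=4$, the vertices are joined by four edges, and the free legs have two momenta $k,k'$.

Its coefficient is a Riemann sum. Up to a relative error $O(\tau^C/L)$, and off the diagonal $k=k'$, it is bounded by $C\la^2\tau L^{-1}\tilde\sigma(k,k')$. Here $\tilde\sigma$ is a sum of terms $\int_0^\tau|S(r,\pm k\pm k')|\,dr$. The terms excluded by Wick ordering are part of the error. By \eqref{osc}, $\sup_k\int\tilde\sigma^2\,dk'\le C$. The entries of $Q_j^0$ are sums of such coefficients over $k'$, so they are $O(\la^2\tau)$.

In the exceptional term, the two matrix legs may be paired with each other. Then we get a diagonal matrix with entries $\la^2\tau L^{-1}\sum_{k'}O(\tau)(|a_{k'}|^2-1)$. They are $\prec\la^2\tau^2L^{-1/2}$, and we include this matrix in $Q_j^2$. Otherwise each matrix leg is paired with a factor $a$, and we call the result $Q_j^1$. We have $\EE\|Q_j^1\|_2^2\le C(\la^2\tau)^2$. The variance of the polynomial $(\la^2\tau)^{-2}\|Q_j^1\|_2^2$ is $O(\tau^C/L)$, so hypercontractivity gives the stated bound.

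(ii) Regard $m_j\otimes m_j$ and $m_j\otimes\bar m_j$ as operators which act on $Y$ and are tested against $X$. After expanding $X$ and $Y$, an operator of norm $\tau^CL^{-c_0}$ contributes an admissible error. Wick terms with at least one contraction are built from local tensors, so only the fully paired part of the expectation survives.

For $m_j\otimes m_j$ the expectation vanishes by charge conservation. Next, by Wick's formula,
$$
\EE|(m_j)_{kk'}|^2=24\la^2L^{-4}\sum\nolimits'2\pi\tau F_\tau(\Om)\prod\chi^2=\frac{\la^2\tau}{L}\big(\sigma(k,k')+O(\tau^C/L)\big).
$$
This gives the main term. The transposed pairing contributes at most $C\la^2\tau^2L^{-1}\|X\|_2\|Y\|_2$ per step, which is admissible.

There remains the term without contractions. It has twelve legs, entries $O(\la^2\tau^2L^{-4})$, and a conservation law at each vertex. In any splitting needed for Lemma~\ref{wick}, each vertex has legs on both sides. So one side contains three legs of the same vertex, and \eqref{count} saves a factor $\ell$ in the count on that side. The Schur test bounds the norm of the sum over $j$ by $\tau^CK^C\la^2\ell^{1/2}$, which is admissible too.
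\end{proof}

\subsection{End of the continuity argument}\label{s53}
By the Lieb--Thirring inequality \cite{LT},
$$
\tr P(t_{j+1})^p\le\tr\big(P(t_j)^p\,(g_j^*g_j)^p\big).
$$
Insert \eqref{step} and expand the power. The terms linear in $N_j$ have zero expectation. The terms linear in $M_j$ are covered by Proposition~\ref{memory}. The terms of second order are covered by Lemma~\ref{aver}(i), where for $Q^2_j$ we expand $P^p$ in the trace norm. The other terms are of the size of $R_j$. So, over a window,
\begin{align*}
\EE\tr P(t^0+\ell)^p&\le\big(1+C_p\la^2\ell+K^C\tau^{-1/2}\big)\,\EE\tr P(t^0)^p\\
&\le(1+2C_p\la^2\ell)\,\EE\tr P(t^0)^p .
\end{align*}
The constant $C_p$ depends only on $p$ and $\chi$. Hence $\EE\tr P(t)^p\le2n\,e^{2C_p\la^2t}$ at all multiples of $\ell$ up to $t_*$.

Choose $p$ so that $K^p\ge L^2$, and then $\delta'$ so that $e^{2C_p\la^2\bar t}\le L^{1/4}$. By Markov's inequality and \eqref{UW}, $\|U\|\le K$ on $[0,t_*]$ with probability $1-o(1)$. The event $\sup_{t\le\bar t}\|a\|\le L$ is overwhelming, by stationarity and It\^o's formula for $\|a\|^2$. With Lemma~\ref{improve}, this shows that (H) implies $\PP(\cG_1(t_*))\ge\frac34$.

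If $\|a\|\le L$, then $\|V_j\|_2\le L^6$. So $\PP(\cG_{3/2}(t_*+L^{-10}))\ge\frac12$, and by Lemma~\ref{ampl} the hypothesis (H) holds for $t_*+L^{-10}$. Since $\PP(\cG_1(0))\ge\frac34$, induction gives (H) for $t_*=\bar t$. This proves (a).

\subsection{Proof of (b) and (c)}
Let $\mathsf w=W(g_j)$, and let $A,Z$ refer to $U(t_j)$. Put $X=(AA^*)^{-1}=1-Z^*Z$, so that $1-ZZ^*=\bar X$. By \eqref{AA}, the increments of $\cD$ and $\tr X$ over one step are
\begin{align*}
\Delta\cD&=\tfrac12\tr\mathsf w\mathsf w^*+\Real\tr\mathsf wZ-\tfrac12\Real\tr(\mathsf wZ)^2+O(n\|\mathsf w\|^3),\\
\Delta\tr X&=-\tr X\mathsf w\bar X\mathsf w^*-2\Real\tr X\mathsf wZ+2\Real\tr X(\mathsf wZ)^2+O(n\|\mathsf w\|^3).
\end{align*}
By \eqref{step}, $\mathsf w-m_j$ is the upper right block of $M_j'+N_j-M_j\Pi_+M_j$, up to a term of the size of $R_j$.

Sum over a window and take expectations. The terms linear in $m_j$ are small by Proposition~\ref{memory}. The terms linear in $\mathsf w-m_j$ are small by Lemma~\ref{aver}(i). Here $Q_j^0$ has no off-diagonal block, and $Q_j^1$ contributes only $O(\la^2\tau\sqrt n)$ per step. The quadratic terms are given by Lemma~\ref{aver}(ii).

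All errors, summed over $[0,\bar t]$, are $O(L\tau^{-1/4})$. By \eqref{sig}, we obtain (b) at the points of the grid. The change of $\cD$ or $\tr X$ within one step is $\prec n\la\tau$, so (b) holds for all $t$.

For (c), note that $0\le X_{kk}\le1$. Divide $[-1+\eta,1-\eta]$ into intervals of length at most $\eta/100$. By \eqref{pos} and the Cauchy--Schwarz inequality,
$$
L^{-2}\sum\sigma(k,k')X_{kk}X_{k'k'}\ge c'_\eta\,(L^{-1}\tr X-3\eta)_+^2 .
$$
So $x(t)=L^{-1}\EE\tr X(t)$ satisfies, for grid times $s<t$,
$$
x(t)+c'_\eta\la^2\tau\sum_{s\le t_j<t}(x(t_j)-3\eta)_+^2\le x(s)+o(1).
$$
If $\la^2t\to\infty$, then taking $s=0$ we find a time $t_j<t$ with $x(t_j)\le3\eta+o(1)$. Taking $s=t_j$ we get $x(t)\le3\eta+o(1)$. As $\eta$ is arbitrary, (c) follows. \qed

\section{Proof of Theorem~\ref{main}}\label{s6}

Put $f(t)=\EE\cD(U(t))$, so that $f(t)/t\to\sum\kappa_i$. By \eqref{subadd} and Theorem~\ref{finite}(b),
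$$
\sum\kappa_i\le\frac{f(\bar t)+n\log2}{\bar t}=(\mu+o(1))\la^2L .
$$
Similarly, by (a), $\kappa_1\le\bar t^{-1}\EE\log\|U(\bar t)\|\le2\la^2/\delta'$. It remains to bound $\sum\kappa_i$ from below.

\subsection{Several intervals}
Let $T=\bar t/2$.

\begin{lemma}\label{aval}
For each fixed $N$ we have $f(NT)=\mu\la^2LNT+o(L\log L)$.
\end{lemma}

\begin{proof}
Now let $g_j=U(jT)U((j-1)T)^{-1}$, with blocks $A_j$ and matrices $W_j$, $Z_j$. For a family of random matrices $X$, depending on $L$, put
$$
\mathsf n_X(R)=\limsup_{L\to\infty}L^{-1}\,\EE\,\#\{\text{singular values of $X$ larger than }R\}.
$$
Call $X$ \emph{small} if $\mathsf n_X(R)=0$ for all $R>0$, and \emph{tight} if $\mathsf n_X(R)\to0$ as $R\to\infty$. By Weyl's inequalities, the product of a small and a tight family is small. Also, if $X^{-1}$ is tight and $Y$ is small, then $(X+Y)^{-1}$ is tight.

By (c), $A_j^{-1}$ is small. By \eqref{AA} and (b),
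$$
\EE\log|\det(1+W_{j+1}Z_j)|=f(2T)-2f(T)=o(L).
$$
The singular values of $1+W_{j+1}Z_j$ are at most $2$, so its inverse is tight.

Let $\tilde Z_j=Z(U(jT))$, and suppose that $\tilde Z_j-Z_j$ is small. This is trivial for $j=1$. Then $(1+W_{j+1}\tilde Z_j)^{-1}$ is tight. By \eqref{ZZ}, $\tilde Z_{j+1}-Z_{j+1}$ is small. So, by induction, $(1+W_{j+1}\tilde Z_j)^{-1}$ is tight for each fixed $j$.

The norm of this inverse is at most $(1-\|W_{j+1}\|)^{-1}\le2\|A_{j+1}\|^2$. By (a), this is at most $2L^2$ with overwhelming probability. Treating separately the singular values above and below $1/R$, we get
$$
\EE\log|\det(1+W_{j+1}\tilde Z_j)|=o(L\log L).
$$
Now use \eqref{AA} $N-1$ times.
\end{proof}

\subsection{The role of the noise}
So far $\nu$ could be zero. The next lemma is the only place where we use $\nu\ge L^{-\Lambda}$.

\begin{lemma}\label{noise}
Let $t'=\nu L^{-20}$. For all $t\ge0$ and $t_1\le L^3$,
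$$
f(t+t'+t_1)\ge f(t)+f(t_1)-C_\Lambda L\log L .
$$
\end{lemma}

\begin{proof}
Let $g_1,g_0,g_2$ be the propagators over the three consecutive intervals, of lengths $t$, $t'$ and $t_1$. Put
$$
\mathcal F=\cD(g_2)+\cD(g_1)-\cD(g_2g_0g_1).
$$
We must bound $\EE\mathcal F$ from above. Let $\eta=(\nu t'/10n)^{1/2}$, so that $t'\le L^{-9}\eta$. The event $\mathcal E=\{\int_t^{t+t'}\|V_2\|\le t'\}$ is overwhelming. By \eqref{subadd}, $\mathcal F\le\cD(g_2)+\cD(g_2g_0)+n\log2$. This bound has polynomial moments uniformly in $t$, so we may discard the complement of $\mathcal E$.

Let $\varphi$ be $0$ before the middle interval, $1$ after it, and linear on it. For real $\theta$ rotate the path, replacing $v(s)$ by $e^{i\theta\varphi(s)}v(s)$. This preserves $\mathcal E$. It replaces $V_2$ by $R_{\theta\varphi}V_2R_{-\theta\varphi}$, where $R_\theta=e^{i\theta\Sigma}$. So $g_1$ is unchanged, $g_2$ becomes $R_\theta g_2R_{-\theta}$, and $g_0$ becomes an entire function $g_\theta$ of $\theta$. The value of $\mathcal F$ on the rotated path is $-\log|F(\theta)|$, where
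$$
F(\theta)=\det\Big[(1,\,W_2)\,R_{-\theta}\,g_\theta\binom1{Z_1}\Big].
$$

On $\mathcal E$, for complex $|\theta|\le2\eta$, the matrix in brackets equals $e^{-i\theta}+e^{i\theta}W_2Z_1+O(t')$. Hence $|F(\theta)|\le3^n$. At $\theta=i\eta$ all its singular values are at least $\eta$, so $|F(i\eta)|\ge\eta^n$. The function $n\log3-\log|F|$ is nonnegative and superharmonic in the upper half-disc of radius $2\eta$. The harmonic measure of this half-disc, seen from $i\eta$, has density at least $c/\eta$ on $[-\eta,\eta]$. Therefore, on $\mathcal E$,
\be\label{harm}
\frac1{2\eta}\int_{-\eta}^\eta\big(n\log3-\log|F(\theta)|\big)\,d\theta\le Cn\log\frac3\eta\le C_\Lambda L\log L .
\ee

The rotation turns the solution of \eqref{eq} with the extra drift $-i\theta v/t'$ on the middle interval into a solution of \eqref{eq}. So, by Girsanov's theorem,
$$
\EE\,1_{\mathcal E}(n\log3+\mathcal F)=\EE\,1_{\mathcal E}\,e^{\theta Y-\theta^2\langle Y\rangle/2}\big(n\log3-\log|F(\theta)|\big).
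$$
Here $Y$ is a stochastic integral, independent of the parameter $\theta$, with quadratic variation
$$
\langle Y\rangle=\frac1{\nu t'^2}\int_t^{t+t'}\sum_k|v_k|^2\,ds .
$$
By Jensen's inequality and stationarity, $\EE e^{2\eta^2\langle Y\rangle}\le\EE e^{\sum|v_k|^2/5n}\le C$. This verifies Novikov's condition and gives $\EE e^{\eta|Y|}\le C$. Average the last identity over $|\theta|\le\eta$, bound the density by $e^{\eta|Y|}$, and use \eqref{harm}.
\end{proof}

Iterating Lemma~\ref{noise} with $t_1=NT$ and using Lemma~\ref{aval}, we get
$$
\sum\kappa_i\ge\frac{f(NT)-C_\Lambda L\log L}{NT+t'}\ge\Big(\mu-\frac{2C_\Lambda}{N\delta'}-o(1)\Big)\la^2L .
$$
Since $N$ is arbitrary, \eqref{sum} follows. \qed

\section{Addenda}\label{s7}

In this section we assume (H) and prove Lemma~\ref{disp}.

\subsection{Regularity of the correlation function}
By Gaussian integration by parts, $\EE E(s,t)$ is diagonal up to a negligible error. Its entries are $c_k(t-s)$ and their conjugates, where $c_k(r)=\EE\,a_{k,+}(0)\overline{a_{k,+}(r)}$.

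\begin{lemma}\label{gal}
For $r$ in a window and $k\in\Z_L\cap[-10,10]$,
$$
\chi(k)^2c_k(r)=\sum_m\hat c_m\,e^{i\om_mr+ix_mk},\qquad\sum_m|\hat c_m|\le K^C ,
$$
with real $\om_m$ and $x_m$.
\end{lemma}

\begin{proof}
Add the modes with $1\le|k|\le10$ to the system. They are free, and for them $c_k=e^{-\nu r}$. Let $a'$ be the solution with the same input and with $\chi$ replaced by $\chi(\cdot+1/L)$. The phase $\Om$ and the pairings are invariant under a common shift of all momenta. So $a'$ has the law of $a$ with shifted indices, and
$$
c_{k+1/L}(r)-c_k(r)=\EE\,a_{k,+}(0)\overline{d_{k,+}(r)},\qquad d=a'-a .
$$
The difference satisfies $d(0)=0$ and
$$
\dot d=(V_2-\nu)d+\sum_{j=3}^6\frac{V_j[d^{j-1}]}{(j-1)!}+L^{-1}\cT'[(a')^5],
$$
where $\cT'$ is a vertex with a bounded coefficient in place of $\prod\chi$.

By Lemmas~\ref{vertex} and \ref{wick}, applied to $a'$ in the Hilbert--Schmidt norm, $[\cT'[(a')^5]]\prec\sqrt L$. Duhamel's formula and \eqref{duh} give, with overwhelming probability,
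$$
\|d\|_\cW\le K^C\big(L^{-1/2}+\|d\|_\cW^2+\|d\|_\cW^5\big).
$$
This holds on every initial part of $[0,t_*]$. By continuity in its length, $\|d\|_\cW\prec L^{-1/2}$.

Since $\max_k|a_k(0)|\prec1$, the discrete gradient of $c$ in $k$ has norm at most $K^CL^{-1/2}$ in $\cW$, with values in $\ell^2$. Summing the gradient from a free mode bounds $c$ by $K^C$ in $\cW$, with values in $\ell^\infty$. The same two bounds then hold for $\chi^2c$. On a cyclic group of order $O(L)$, the $\ell^1$ norm of the Fourier coefficients of a function is at most $C$ times its supremum plus $C\sqrt L$ times the $\ell^2$ norm of its gradient. Apply this to each cosine coefficient.
\end{proof}

\subsection{Proof of Lemma~\ref{disp}}\label{s72}
The four mean edges are diagonal. So the corresponding legs of the two vertices have the same momenta $k_1,\dots,k_4$ and opposite charges. Let $k_5$ and $k_6$ be the momenta of the summed and the fixed free leg of $w$, and let $\Om$ be the phase at $w$. The phase at $\cT$ is $-\Om$ plus a function of $k_5$.

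Write the sum of moduli as a sum with unimodular coefficients. Fix $t\in[t_j,t_{j+1}]$ and expand the edges in $s$, using Lemma~\ref{gal} for three of them, say the first three. It suffices to bound, uniformly in $\om'$,
\be\label{goal}
L^{-4}\Big|\int_{s\in J',\,s<t_j}e^{i\om's}\sum\nolimits'\zeta(k_4,k_5)\,e^{i(x_1k_1+x_2k_2+x_3k_3)}e^{-i(t-s)\Om}\,ds\Big| .
\ee
Here $|\zeta|\le1$, and the prime excludes pairings at both vertices. The sum is taken over the solutions of the conservation law with $|k_4|,|k_5|<1$ and $|k_1-k_3|,|k_2-k_3|\le2$. We show that \eqref{goal} is at most
\be\label{goal2}
K^C\big(\langle t-t_j\rangle^{-1/2}+L^{\gamma-1}\big).
\ee
Multiplying by $\la^2$ and integrating in $t$ then proves the lemma.

By \eqref{forms}, $3L^2\Om=Q(x,y)-Q(x',y')$. Here $Q$ is $\pm6xy$ or $\pm2(x^2-xy+y^2)$. The integers $x,y$ are $L$ times the differences of momenta in the first triple, and $x',y'$ are the same for the second triple. In particular, $\Om$ is a nondegenerate quadratic function of four variables.

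\emph{Removal of the prime.} The excluded terms lie on a bounded number of hyperplanes. On each of them, the quadratic part of $\Om$ is nonzero along some fixed integer direction. So at most $CL^2(L^2/\ell)^{1/2}$ of its points have $\Om$ in a given interval of length $1/\ell$. By \eqref{kernel}, they contribute at most $K\ell^{1/2}L^{-1}\le KL^{\gamma-1}$.

\emph{Factorization.} When the first three charges are equal, $x$ and $y$ obey a congruence modulo $3$, which we detect by characters. The full sum, multiplied by $L^{-4}$, is then a combination of at most three products $S_1(r)S_2(r)$. Here $r=t-s$, $\alpha=r/6\pi L^2$, and
$$
S_1=L^{-2}\!\!\sum_{|x|,|y|\le2L}\!\!e^{-2\pi i\alpha Q(x,y)+i(\beta x+\beta'y)},\qquad
S_2=L^{-2}\!\!\sum_{|x'|,|y'|\le2L}\!\!\zeta'(x',y')\,e^{2\pi i\alpha Q(x',y')},
$$
with real constants $\beta,\beta'$ and $|\zeta'|\le1$. We claim that
\be\label{S12}
\int_0^{\bar t}|S_2|^2dr\le K^C,\qquad\int_{r_0}^{\bar t}|S_1|^2dr\le K^C\big(\langle r_0\rangle^{-1}+\bar tL^{-2}\big).
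\ee
With $r_0=t-t_j$ and the Cauchy--Schwarz inequality, this gives \eqref{goal2}.

The first integral is at most $C\bar tL^{-4}$ times the number of pairs of points at which the values of $Q$ differ by $O(L^2/\bar t)$. By the divisor bound this number is at most $K(L^4/\bar t+L^2)$, and $\bar t\le L^2$.

For the second, use Weyl differencing and \cite[Lemma~2.2]{Vau}. If $b/q$ is a reduced fraction with $|\alpha-b/q|\le q^{-2}$, then
$$
|S_1|\le CL^{-2}\sum_{|m|\le CL}\min\big(L,\operatorname{dist}(\alpha m,\Z)^{-1}\big)\le C\log L\,\big(q^{-1}+L^{-1}+qL^{-2}\big).
$$
Let $1\le R\le L$. By Dirichlet's theorem we can choose $q\le L^2/R$ with $|q\alpha-b|\le R/L^2$. Then $|S_1|>C'R^{-1}\log L$ forces $q\le R$.

If $b=0$, this means that $r\le CR$. If $b\ge1$, then $b\le Cq\bar t/L^2$, and each pair $(b,q)$ allows an interval of $r$ of length $CR/q$. These intervals have total length at most $CR^2\bar t/L^2$. Summation over dyadic $R$ gives \eqref{S12}. \qed

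\end{document}
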